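\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\frac}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\bw}{\mathbf W}
\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
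\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{Well-posedness for two-dimensional hydroelastic waves down to the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional irrotational hydroelastic waves in deep water. Wan and Yang proved local well-posedness in $\cH^s=H^{s+3/2}\times H^s$ for $s>\f34$. We prove that on the real line it holds for all $s>-\f38$, for data of any size whose surface is an embedded curve. In arclength variables the flow is Lipschitz continuous in a weaker norm, and we show that this property fails for every $s<-\f38$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textbf{hydroelastic wave} travels on a fluid covered by a thin elastic sheet, such as floating ice. We consider the massless model of Toland \cite{To}, without gravity and with unit rigidity. The fluid fills an infinitely deep planar domain $\Omega_t$ below a curve $\Sigma_t$ that moves with it, and
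\begin{equation}\label{Euler}
\mathbf u_t+\mathbf u\cdot\nabla\mathbf u=-\nabla p,\quad \operatorname{div}\mathbf u=\operatorname{curl}\mathbf u=0\quad\text{in }\Omega_t,\qquad p=\kappa_{xx}+\nu\kappa^3\quad\text{on }\Sigma_t .
\end{equation}
Throughout, $x$ is arclength and $\kappa$ is curvature. The physical value is $\nu=\f12$, but we allow any $\nu\in\R$.

\subsection{Earlier well-posedness results}
For the Sobolev theory of water waves we refer to Wu \cite{Wu} and Lannes \cite{La}, and at low regularity to Alazard, Burq \& Zuily \cite{ABZ} and Ai, Ifrim \& Tataru \cite{AIT}. Regular hydroelastic waves were constructed by Ambrose \& Siegel \cite{AS}, Liu \& Ambrose \cite{LA} and Wang \& Yang \cite{WaY}. A different model, with linear elasticity, is treated by Alazard, Shao \& Yang \cite{ASY}.

The closest work, and the best result known to us for \eqref{Euler}, is that of Wan \& Yang \cite[Theorem 1.2]{WY}. Using modified energies, they obtain local well-posedness in $\cH^s$ for $s>\f34$. They later studied modulational instability in \cite{WY2}.

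A scalar analogue is the dispersion generalized Benjamin--Ono equation of order $\f52$. It is locally well-posed in $H^s$ for $s>-\f38$, by Herr \cite{He} under a low frequency condition and by Ai \& Liu \cite{AL} in general.

\subsection{Hydroelastic waves in holomorphic and arclength coordinates}
Let $H=-i\operatorname{sgn}D$ and $\mathbf P=\f12(I-iH)$. Let $Z=\alpha+W$ map the lower half-plane conformally onto $\Omega_t$, and let $Q$ be the complex potential. With $J=|Z_\alpha|^2$ and $F=\mathbf P[(Q_\alpha-\bar Q_\alpha)/J]$, the problem reads
\begin{equation}\label{Hol}
W_t+F(1+W_\alpha)=0,\qquad Q_t+FQ_\alpha+\mathbf P\big[|Q_\alpha|^2/J\big]+2\mathbf P[\kappa_{xx}+\nu\kappa^3]=0,
\end{equation}
where $\p_x=J^{-1/2}\p_\alpha$ and $\kappa=\p_x\arg Z_\alpha$. (The formula printed in \cite[(1.5)]{WY} is the case $\nu=-2$.) As in \cite{WY}, we regard \eqref{Hol}, after differentiation, as a closed system for the holomorphic pair
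\[
(\bw,R)=\Big(W_\alpha,\f{Q_\alpha}{1+W_\alpha}\Big)\in\cH^s:=H^{s+\f32}(\R)\times H^s(\R).
\]
Scaling corresponds to $s=-1$, and the physical energy to $s=-\f12$.

We also use the arclength parametrization $z(t,x)$, as in \cite{HLS,AS}. Write $z_x=e^{i\theta}$ and $z_t=(T+iU)e^{i\theta}$, and let $v$ be the tangential velocity of the fluid. Then $v-iU=Re^{i\theta}$. The normal velocity is $U=\cG(\theta)v$, where $\cG(\theta)\p_x$ is the Dirichlet--Neumann operator. The identity $z_{xt}=z_{tx}$ and Bernoulli's law give
\begin{equation}\label{Arc}
\theta_t=U_x+T\theta_x,\qquad v_t=\p_x\Big(Tv+\f{U^2-v^2}2-\theta_{xxx}-\nu\theta_x^3\Big),\qquad T=\p_x^{-1}(\theta_xU),
\end{equation}
with $\p_x^{-1}=\int_{-\infty}^x$. The pair $(\theta,v)$ is also measured in $\cH^s$.

We call $(\theta,v)$ \emph{embedded} if $z$ is injective. We call $(\bw,R)$ embedded if $\inf|1+\bw|>0$ and $Z$ is injective on $\R$. \emph{Smooth} means belonging to every $\cH^m$.

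\subsection{Main results of this paper}

\begin{theorem}\label{t:Main}
Let $\nu\in\R$ and $s>-\f38$. The systems \eqref{Hol} and \eqref{Arc} are locally well-posed in $\cH^s(\R)$. More precisely, every embedded datum has a neighborhood $\mathcal U$ in $\cH^s$ and a time $\tau>0$ with the following properties.
\begin{enumerate}
\item Each smooth datum in $\mathcal U$ generates a unique smooth embedded solution on $[0,\tau]$.
\item The solution map extends uniquely to a continuous map $\mathcal U\to C([0,\tau];\cH^s)$.
\item Given $s'>-\f{11}8$ close enough to $-\f{11}8$, one can choose $\mathcal U$ and $\tau$ so that the solutions of \eqref{Arc} satisfy
\begin{equation}\label{Lip}
\sup_{0\le t\le\tau}\|(\theta-\tilde\theta,v-\tilde v)(t)\|_{\cH^{s'}}\le C\|(\theta-\tilde\theta,v-\tilde v)(0)\|_{\cH^{s'}} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
This lowers the threshold of \cite{WY} by $\f98$ derivatives. The curvature may be unbounded, and the velocity on the surface need not be in $L^2$. The rough solutions of \eqref{Arc} are also unique in the space $\cX^{\sigma_0}$ defined in \eqref{Xnorms}.
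\end{remark}

The second result shows that the exponent in Theorem \ref{t:Main} cannot be lowered.

\begin{theorem}\label{t:Sharp}
Let $\nu\ne-\f{23}{42}$, $s<-\f38$ and $s'\ge-\f32$. There are no constants $r,\tau,C>0$ such that the smooth embedded data with $\|(\theta,v)\|_{\cH^s}\le r$ all generate smooth solutions of \eqref{Arc} on $[0,\tau]$ which pairwise satisfy \eqref{Lip}.
\end{theorem}

\begin{remark}
We do not settle the endpoint $s=-\f38$. Theorem \ref{t:Sharp} concerns property (3) only: whether a merely continuous flow exists below $-\f38$, for instance in the energy space, remains open. The proof uses dispersion on the line and does not cover the periodic problem.
\end{remark}

\subsection{Key difficulties and strategy of proof}
In \eqref{Arc} the principal part has constant coefficients. Three difficulties remain.

\textbf{1. An unbounded transport velocity.} The function $T$ does not decay at infinity, and for $s<-\f14$ the product $\theta_xU$ is not controlled at a fixed time. We show that the worst part of $T$ is the time derivative of a small function.

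\textbf{2. Dispersion on unit time intervals.} The lowest frequencies of the transport term are kept in the linear flow, an intermediate range is removed by a gauge transformation, and the rest by a normal form. This division follows Ai \& Liu \cite{AL}, whose Strichartz estimates assume a bounded velocity. We use instead the interaction Morawetz method of Planchon \& Vega \cite{PV} and Ifrim \& Tataru \cite{IT}, on short frequency intervals.

\textbf{3. Large data and differences.} We add one dyadic frequency at a time and estimate the increment of the nonlinearity for complex arguments. Only the first shape derivative of $\cG$ is needed. Difference and higher regularity bounds then follow from Cauchy's inequality.

Section \ref{s:Lin} contains the linear theory and Section \ref{s:Non} the nonlinear estimates. The two theorems are proved in Sections \ref{s:LWP} and \ref{s:Sharp}. Appendix \ref{s:DN} treats the operator $\cG$, and Appendix \ref{s:Res} computes the resonant cubic coefficient.

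\section{Estimates for the linear flow with transport}\label{s:Lin}

\subsection{Notation}
Put $\sigma=s+\f32$. Fix $0<\e\ll\de\le10^{-3}$ with $\f98+3\de\le\sigma$, and set
\[
\sigma_0=\tfrac98+2\de,\qquad \Lambda_L=L^{\f54-\de},\qquad \mu_N=N^{-\f14-\de},\qquad\omega(\xi)=|\xi|^{\f52}.
\]
Functions live on $[0,\tau]\times\R$ with $\tau\le1$. We write $L^pL^q=L^p_tL^q_x$ and $L^p=L^pL^p$.

The frequencies $K,L,M,N\ge1$ are dyadic. Let $P_{\le\lambda}=\chi(D/\lambda)$, where $0\le\chi\le1$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ and $u_N=P_Nu$. Put $\Delta_1=[-8,8]$ and $\Delta_N=\{N/8\le|\xi|\le8N\}$ for $N\ge2$. The enlarged projection $\tilde P_N$ has symbol supported in $\Delta_N$, and $\tilde P_NP_N=P_N$.

We write $\Av(f_1,\dots,f_n)$ for any expression $\int\prod_j|f_j(t,x+y_j)|\,d\pi(y)$ with $\pi$ a probability measure. A \emph{form of size $c$} is a translation invariant multilinear operator whose kernel has mass $O(c)$, so that it is $O(c\Av)$ pointwise. If a multiplier has size $c$ and is smooth at scale $N$, its commutator with a function $b$ is a form of size $c/N$ in $b_x$ and the argument.

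We identify $(\theta,v)$ with $u=(u^+,u^-)$, where $u^\pm=\theta\pm i\mathfrak m(D)^{-1}v$. Here $\mathfrak m>0$ is smooth and even, and equals $|\xi|^{3/2}$ for $|\xi|\ge\f18$. Norms and sizes always refer to $u^\pm$; thus $\|u\|_{H^\sigma}\approx\|(\theta,v)\|_{\cH^s}$. Set
\[
V=U-Hv,\qquad \cD(T,u)=(T\theta_x,\p_x(Tv)),\qquad \cP u=(\theta_t-|D|v,\ v_t+\p_x^4\theta).
\]
On $|\xi|\ge\f18$ the operator $\cP$ acts on $u^\pm$ as $\p_t\pm i\omega(D)$. The system \eqref{Arc} becomes
\begin{equation}\label{Eq}
\cP u=\cN(u):=\Big(V_x,\ \p_x\Big[\f{(Hv)^2-v^2}2+VHv+\f{V^2}2-\nu\theta_x^3\Big]\Big)+\cD(T,u).
\end{equation}
At frequency $N$ we use the transport operator
\[
A[b]=\tfrac12p(D)(b\p_x+\p_xb)p(D),\qquad p(D)=\tilde P_NP_{\le\bar N},\qquad a(\xi)=\xi p(\xi)^2 .
\]
It is skew-adjoint for real $b$, and differs from $iba(D)$ by a form of size $1$ in $b_x$ and the argument. The parameter $\bar N$ equals $\infty$ except in the Galerkin scheme of Section \ref{s:LWP}. This section is uniform in $\bar N$.

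\subsection{Bilinear estimates}
An \emph{$N$-wave} is a scalar function $w$ with spectrum in $\Delta_N$ such that
\[
\|w\|_{L^\infty L^2}+\|(\p_t\pm i\omega(D)+iba(D))w\|_{L^1L^2}\le1
\]
for some sign, some $\bar N$, and some real $b$ with $|b|\le N^{1/4}$ and $\|b_x\|_{L^1L^\infty}\le1$. Taking suprema over all $N$-waves, define
\begin{gather*}
\|g\|_{\cZ_N}=\sup_w\|gw\|_{L^2},\qquad \|g\|_{\cY_N}=\sup_w\|gw^2\|_{L^1},\\
\|u\|_{\cS_N}=\|u\|_{L^\infty L^2}+N^{\f18-\e}\|u\|_{L^4L^\infty}+\sup_{\|g\|_{\cZ_N}\le1}\|gu\|_{L^2}.
\end{gather*}
These norms are monotone in the modulus and invariant under spatial translations, so they are compatible with $\Av$. They satisfy $\|g\|_{\cY_N}\le\|g\|_{\cZ_N}\le\|g\|_{L^2L^\infty}$ and
\begin{equation}\label{Holder}
\|gh\|_{\cY_N}\le\|g\|_{\cZ_N}\|h\|_{\cZ_N},\qquad \|guw\|_{L^1}\le\|g\|_{\cY_L}^{\f12}\|g\|_{\cY_N}^{\f12}\|u\|_{\cS_L}\|w\|_{\cS_N}.
\end{equation}

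Let $w$ have spectrum in a bounded interval $I$ and solve $(\p_t\pm i\omega(D)+iba(D))w=f$ with $b$ real. For a real symbol $\varphi$, let $j_\varphi$ be the sesquilinear form in $w$ with symbol
\[
\f{\varphi(\xi)-\varphi(\xi')}{\xi-\xi'}=\int_0^1\varphi'(\xi'+\varsigma(\xi-\xi'))\,d\varsigma .
\]
Then
\begin{equation}\label{Flux}
\p_t|w|^2+\p_xj=e,\qquad j=\pm j_\omega+bj_a,\qquad e=b_xj_a+2\Re(f\bar w).
\end{equation}
The integral formula gives $|j_\varphi-c|w|^2|\le\|\check\psi\|_{L^1_x}\Av(w^2)$ whenever $\psi=\varphi'-c$ on $I$. Hence, if $|b|\le N^{1/4}$ and $I\subset\{|\xi|\sim N\}$ has center $\xi_I$,
\begin{equation}\label{FluxErr}
\big|j\mp\omega'(\xi_I)|w|^2\big|\lesssim(N^{\f12}|I|+N^{\f14})\Av(w^2).
\end{equation}
For $I=[-8N,8N]$ we get $|j|\lesssim N^{3/2}\Av(w^2)$. Put $\cM(w)=\|w\|_{L^\infty L^2}^2+\|e\|_{L^1}$.

\begin{lemma}\label{l:Mor}
Let $w_1,w_2$ be as above, with $|j_i-c_i|w_i|^2|\le\f14|c_1-c_2|\Av(w_i^2)$. Then $|c_1-c_2|\,\|w_1w_2\|_{L^2}^2\lesssim\cM(w_1)\cM(w_2)$.
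\end{lemma}

\begin{proof}
Let $\mathcal I(y)=\|w_1w_2(\cdot+y)\|_{L^2}^2$, which is bounded by Bernstein's inequality. Differentiate $\iint_{x<x'}|w_1(x)|^2|w_2(x'+y)|^2$ in time using \eqref{Flux}, and integrate over $[0,\tau]$. This gives
\[
|c_1-c_2|\,\mathcal I(y)\le C\cM(w_1)\cM(w_2)+\tfrac12|c_1-c_2|\sup\mathcal I .
\]
Now take the supremum over $y$.
\end{proof}

\begin{lemma}\label{l:Bil}
There is a dyadic constant $C_0$ such that
\begin{align}
\|u\|_{\cZ_N}&\lesssim N^{-\f34}\|u\|_{\cS_M}&&\text{if }M\le N/C_0,\label{Bil}\\
\|u\|_{\cZ_N}&\lesssim N^{-\f34+\e}M^{\f58}\|u\|_{\cS_M}&&\text{if }M\lesssim N.\label{BilLoss}
\end{align}
If $M=1$ and $u$ has spectrum in $\Delta_1$, the same bounds hold for $Hu$ with an extra factor $\log(2N)$.
\end{lemma}

\begin{proof}
Split an $N$-wave into $O(1)$ pieces with spectra in intervals of length $cN$, where $c$ is small. The commutators have norm $O(\|b_x\|_{L^\infty_x})$, so each piece has $\cM\lesssim1$. Apply Lemma \ref{l:Mor} to such a piece, with $|c_1|\sim N^{3/2}$, and to an $M$-wave, with $c_2=0$. It follows that $N$-waves have $\cZ_M$ norm $O(N^{-3/4})$, which is \eqref{Bil}. For $M\sim N$, \eqref{BilLoss} follows from the $L^4L^\infty$ norm. For $Hu$, decompose dyadically down to frequency $N^{-2}$ and bound the remainder in $L^\infty$.
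\end{proof}

\subsection{The Strichartz estimate}
We call $b=b'+b''$ \emph{good at frequency $N$, with constant $\cA$,} if the following hold. The functions $b'$, $b''$ and an auxiliary function $b^\sharp$ are real. The spectra of $b'$ and $b^\sharp$ lie in $\Delta_1$, that of $b''$ lies in $|\xi|\le2\mu_N$, and
\begin{gather*}
\|b'\|_{\cS_1}+\|b^\sharp\|_{\cS_1}+N^{-\f14}\|b^\sharp_t\|_{L^2}+N\|b'-b^\sharp\|_{L^2}\le\cA,\\
\|b''\|_{L^\infty}\le N^{\f14-\de},\qquad\|b''_x\|_{\cY_N}\le N^{-\f54}.
\end{gather*}
This class is convex. In the rest of this section, either $b=0$, or $b$ is good, $N\ge N_0(\cA)$ and $\tau\le\tau_0(\cA)$. In both cases $|b|\le N^{1/4}$, $\|b_x\|_{L^1L^\infty}\le1$, and $\|A[b]\|_{L^2_x\to L^2_x}\le C\Lambda_N$. Let $S(t)$ be the propagator of $\cP+A[b]$ on functions with spectrum in $\Delta_N$.

\begin{lemma}\label{l:Str}
We have $\|S(t)w_0\|_{\cS_N}\le C\|w_0\|_{L^2_x}$, with $C$ independent of $\cA$.
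\end{lemma}

\begin{proof}
Take $N$ large and $\|w_0\|_{L^2_x}=1$. Let $w$ be the $+$ component of $S(t)w_0$; the other is symmetric. It is a bounded multiple of an $N$-wave, so it suffices to prove
\begin{equation}\label{Str}
\|w\|_{L^4L^\infty}^2\lesssim_\cA N^{-\f14}\log N .
\end{equation}

\emph{Gauge transformation.} Define
\[
\phi=\p_x^{-1}P_{>N^{-1/2}}b^\sharp,\qquad\Gamma=\f{a(D)}{\omega'(D)},\qquad\tilde w=w+i\phi\Gamma w,\qquad\tilde b=b''+P_{\le N^{-1/2}}b^\sharp .
\]
Then $\Gamma$ has size $N^{-1/2}$, $\|\phi\|_{L^\infty}\lesssim N^{1/4}$ and $\|\phi_t\|_{L^2L^\infty}\lesssim N^{1/2}$. In particular $|\tilde w-w|\lesssim N^{-1/4}\Av(w)$, so we may prove \eqref{Str} for $\tilde w$. We have $b-\tilde b=\phi_x+(b'-b^\sharp)$, and $[i\omega(D),\phi]\Gamma-\phi_xa(D)$ is bounded on $L^2_x$. Therefore
\[
f:=(\p_t+i\omega(D)+i\tilde ba(D))\tilde w=\phi\Gamma(\phi_xa(D)w)-[\tilde ba(D),\phi\Gamma]w+O_{L^1L^2}(1).
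\]
By \eqref{Bil}, the first term has $L^2$ norm $O(N^{\f14-\f12+1-\f34})=O(1)$. The commutator has norm $O(N^{-1/4})$. Thus $\|f\|_{L^1L^2}\lesssim1$. Also $\|\tilde b_x\|_{\cY_N}\lesssim N^{-5/4}$, again by \eqref{Bil}.

\emph{Short frequency intervals.} For $N^{-1/4}\le\lambda\ll N$, let $P_I$ be a partition of unity formed by translates of one bump function at scale $\lambda$. Bessel's inequality gives $\sum_I|P_Ih|^2\lesssim\Av(h^2)$. The function $w_I=P_I\tilde w$ solves the same equation with source
\[
f_I=P_If+i[\tilde b,P_I]a(D)\tilde P_I\tilde w,
\]
where $\tilde P_I$ is a fixed enlargement of $P_I$. Here we used that $\tilde b$ has frequency at most $2\lambda$. The last term is $O(\lambda^{-1}\Av(\tilde b_x,a(D)\tilde P_I\tilde w))$, with a measure independent of $I$. By Cauchy--Schwarz in $I$,
\[
\sum_I\|f_Iw_I\|_{L^1}\lesssim1+N\lambda^{-1}\|\tilde b_x\|_{\cY_N}\lesssim1 .
\]
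Hence $\sum_I\cM(w_I)\lesssim1$ by \eqref{Flux}.

Let $I,I'$ lie on the same half-line at distance $\sim C\lambda$, with $C$ large. By \eqref{FluxErr} and Lemma \ref{l:Mor},
\[
\|w_Iw_{I'}\|_{L^2}\lesssim(N^{\f12}\lambda)^{-\f12}\big(\cM(w_I)+\cM(w_{I'})\big).
\]
Let $\tilde w_\pm$ be the positive and negative frequency parts of $\tilde w$. The part of $|\tilde w_\pm|^2$ at frequency $\sim C\lambda$ involves $O(1)$ intervals $I'$ for each $I$. By Bernstein's inequality its $L^2L^\infty$ norm is $O(N^{-1/4})$. The part at frequency $\lesssim N^{-1/4}$ obeys the same bound, because $|\tilde w_\pm|^2\in L^\infty L^1$. Summing over dyadic $\lambda$ proves \eqref{Str}.
\end{proof}

\subsection{The inhomogeneous problem}
For $L\ge M$ and functions with spectrum in $\Delta_M$, let
\[
\|u\|_{\cX_{M,L}}=\|u\|_{\cS_M}+\inf_{u'}\Big\{\|u'\|_{\cS_M}+\f LM\Big(\Lambda_L^{-1}\|\cP u'\|_{L^2}+\Lambda_L\|u-u'\|_{L^2}\Big)\Big\}.
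\]
A near minimizer $u'$ will be called a \emph{regularization} of $u$. We set
\begin{equation}\label{Xnorms}
\|u\|_{(L)}=\sup_{M\le L}M^{\sigma_0}\|u_M\|_{\cX_{M,L}},\quad \|u\|_{\cX^{\sigma'}}=\sup_L\sup_{M\le L}M^{\sigma'}\|u_M\|_{\cX_{M,L}},\quad \|u\|_{\cX^-}=\sup_L\f{\|u\|_{(L)}}L .
\end{equation}
The last norm is used for differences. For $L\ge N$, a \emph{test function} is a function $w$ with spectrum in $\Delta_N$ and $\|w\|_{\cS_N}+\Lambda_L^{-1}\|\cP w\|_{L^2}\le1$. With the space-time pairing, put
\begin{equation}\label{Fnorm}
\|f\|_{\cF_{N,L}}=\f LN\log(2L)\Big[\Lambda_L^{-1}\|f\|_{L^2}+\sup_{w\text{ test}}|\langle f,w\rangle|\Big].
\end{equation}
For $L<N$ we set $\cF_{N,L}=\cF_{N,N}$.

\begin{proposition}\label{p:Lin}
Let $(\cP+A[b])u=\sum_Lf^L$, where $u$ and the $f^L$ have spectrum in $\Delta_N$. For $L'\ge N$,
\begin{equation}\label{Lin}
\|u\|_{\cX_{N,L'}}\le C\|u(0)\|_{L^2_x}+C\sum_L\min(1,L'/L)\|f^L\|_{\cF_{N,L}},
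\end{equation}
with $C$ independent of $\cA$. If $b$ and $\tilde b$ are good, and $\tilde u$ is the solution for $\tilde b$ with the same datum and source, then
\begin{equation}\label{Stab}
\|u-\tilde u\|_{\cX_{N,L'}}\lesssim_\cA L'\log N\,\|b-\tilde b\|_{\cB_N}\Big(\|u(0)\|_{L^2_x}+\sum_L\|f^L\|_{\cF_{N,L}}\Big).
\end{equation}
Here $\|\dot b\|_{\cB_N}$ is the infimum of
\[
\|e\|_{L^2L^\infty}+\|\ell\|_{L^\infty}+\Lambda_N^{-1}\|\ell_t\|_{L^2L^\infty}+N^{\f32}\|\ell_x\|_{\cY_N}
\]
over decompositions $\dot b=\ell_t+e$ in which $\ell$ has spectrum in $|\xi|\le2\mu_N$.
\end{proposition}

\begin{proof}
The argument for \eqref{Lin} adapts the $U^2$--$V^2$ method of \cite{HHK}. The datum is handled by Lemma \ref{l:Str} with $u'=u$, since $\Lambda_N\le N\Lambda_{L'}/L'$. So let $u(0)=0$, and take one source $f=f^L$, $L\ge N$, for which the bracket in \eqref{Fnorm} equals $1$. Put $h=S^{-1}u$. We claim that for disjoint intervals $(t_j,t_j')$ of length at most $l$,
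\begin{equation}\label{Var}
\sum_j\|h(t_j')-h(t_j)\|_{L^2_x}^2\lesssim\min(1,l\Lambda_L^2).
\end{equation}
The bound $l\Lambda_L^2$ is Cauchy--Schwarz. For the other one, pair $f$ with $\sum_j1_{(t_j,t_j')}S(t)w_j$, where $\sum\|w_j\|_{L^2_x}^2=1$. Replace each indicator by a Lipschitz cutoff which is supported in the same interval and has transitions of length $\Lambda_L^{-2}$, and discard shorter intervals. The error is $O(\Lambda_L^{-1})$ in $L^2$. The result is a bounded multiple of a test function, because the $\cS_N$ norm is square summable over disjoint time intervals. This proves \eqref{Var}. (For $N=1$ one uses $(S^*)^{-1}$ in place of $S$; its generator is bounded.)

Let $h_k$ be the step approximation of $h$ on the grid $2^{-k}\tau\mathbb Z$. By \eqref{Var} and Lemma \ref{l:Str},
\[
\|S(h_{k+1}-h_k)\|_{\cS_N}\lesssim\min(1,2^{-k/2}\Lambda_L).
\]
Hence $\|u\|_{\cS_N}\lesssim\log(2L)$. If $L\le L'$, take $u'=u$ and note that $L'\Lambda_L/\Lambda_{L'}\le L$. If $L>L'$, extend $h$ by zero to $t<0$ and take
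\[
u'(t)=S(t)\,l^{-1}\int_0^lh(t-t')\,dt',\qquad l=\Lambda_{L'}^{-2}.
\]
The time translates of $h$ satisfy \eqref{Var}, so $\|u'\|_{\cS_N}\lesssim\log(2L)$. Averaging \eqref{Var} over shifted grids gives $\|h-h(\cdot-t')\|_{L^2}^2\lesssim t'$. Therefore $\|u-u'\|_{L^2}\lesssim\Lambda_{L'}^{-1}$ and $\|\cP u'\|_{L^2}\lesssim\Lambda_{L'}$. This proves \eqref{Lin}.

For \eqref{Stab}, differentiate along the segment from $b$ to $\tilde b$, and normalize $\dot b=\ell_t+e$ in $\cB_N$. Then $y=\dot u+A[\ell]u$ solves
\[
(\cP+A[b])y=A[\ell]\sum_Lf^L-A[e]u+[A[b],A[\ell]]u\pm[i\omega(D),A[\ell]]u .
\]
Since $|\ell_x|\lesssim\mu_N$, the second and third terms are $O(N\|u\|_{\cS_N})$ in $L^2$. The last is a form of size $N^{5/2}$ in $(\ell_x,u)$. By \eqref{Holder} and $N^{3/2}\mu_N=\Lambda_N$, its $\cF_{N,N}$ norm is $O(N\log N\|u\|_{\cS_N})$. Finally, $\|[\cP,A[\ell]]w\|_{L^2}\lesssim N\Lambda_N\|w\|_{L^\infty L^2}$. So $A[\ell]$ has norm $O(N)$ on $\cX_{N,L'}$ and on test functions, and by duality on $\cF_{N,L}$. Applying \eqref{Lin} to $y$ gives \eqref{Stab}.
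\end{proof}

\section{Estimates for the nonlinear terms}\label{s:Non}

Fix an embedded datum $u^0=(\theta^0,v^0)$. Let $\cO$ be the complex $H^1$ ball about $\theta^0$ given by Lemma \ref{l:DN} with $q=1/\e$, and let $c\cO$ denote concentric balls. Fix $K_0$ such that $P_{\le K}\theta^0\in\f18\cO$ for $K\ge K_0$.

We treat the pieces $u_M$, with spectrum in the support of $P_M$, as independent complex variables, and write $u_{\le K}=\sum_{M\le K}u_M$. A family $(u_M)_{M\le L}$ is \emph{admissible} if $\|u\|_{(L)}\le\cA$ and $\theta_{\le K}(t)\in\cO$ for $K_0\le K\le L$. For a nonlinear expression $\Psi$ we put
\[
\Psi^{\le K}=\Psi(u_{\le K}),\qquad \Psi^K=\Psi^{\le K}-\Psi^{\le K/2}\quad(K>K_0),\qquad\Psi^{K_0}=\Psi^{\le K_0}.
\]
Constants may now depend on $\cA$ and $\theta^0$. The symbol $\la$ allows in addition the power $C\e$ of the largest frequency involved. For an admissible family,
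\begin{equation}\label{Sizes}
\|\theta_M\|_{L^\infty L^2}\lesssim M^{-\f98-2\de},\qquad\|\theta_M\|_{L^4L^\infty}\la M^{-\f54-2\de},\qquad\|\theta_M\|_{\cZ_N}\la N^{-\f34}M^{-\f12-2\de}\quad(M\lesssim N).
\end{equation}
The functions $v_M$ and $Hv_M$ obey these bounds with an extra factor $M^{3/2}$. Accordingly we allow $Hv_1$ as an argument of a form in $u_1$.

Lemma \ref{l:DN}(a) gives, for every $j$,
\begin{equation}\label{Crude}
\|\p_x^jV^{\le K}\|_{L^\infty L^2}+\|\p_x^{j+1}T^{\le K}\|_{L^\infty L^1}\lesssim_jK^{j+C}.
\end{equation}
So the parts of these functions at frequencies $N\ge K^{1+\e}$ are $O(N^{-\infty})$. We call such errors negligible, and use Bernstein's inequality at frequency $K^{1+\e}$. The estimates below are immediate from \eqref{Crude} when all frequencies are bounded, so we assume that the largest one is large.

\subsection{The normal velocity}
The quadratic part of $V$ is
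\[
B(\theta,v)=-|D|(YHv)-\p_x(Yv),\qquad Y=\p_x^{-1}\theta .
\]
Let $\xi_1$ and $\xi_2$ be the frequencies of $\theta$ and $v$, and $\xi=\xi_1+\xi_2$. The symbol of $B$ is
\begin{equation}\label{Bsym}
-2(\xi/\xi_1)1_{\xi\xi_2<0},\qquad\text{and }|\xi_1|=|\xi|+|\xi_2|\text{ on its support.}
\end{equation}
We write $K_*$ for a dyadic number comparable to $K^{1-2\e}$.

\begin{lemma}\label{l:V}
For an admissible family and $K\le L$,
\begin{gather}
\|V^{\le K}\|_{L^\infty H^{1/4}}\lesssim1,\qquad\|V^K\|_{L^2L^\infty}\la K^{-1-4\de},\label{V1}\\
\|V^{\le K}\|_{\cY_N}\la N^{-\f98},\qquad\|V^{\le K}\|_{\cZ_N}\la N^{-\f6{11}}\qquad(K\le N/C_0).\label{V2}
\end{gather}
Moreover, for large $K$ and $N\la K$,
\begin{equation}\label{V3}
V^K=B^K-|D|(V^{\le K_*}\p_x^{-1}\theta_K)+G^K,\qquad\|P_NG^K\|_{L^1L^2}\la N^{-\f14}K^{-\f{15}8-4\de}.
\end{equation}
The function $V^K$, and likewise each of the three terms in \eqref{V3}, satisfies
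\begin{equation}\label{V4}
\|P_NV^K\|_{L^2}\la NK^{-\f{15}8-4\de}.
\end{equation}
In particular $\|V^K\|_{L^2H^{-1/8}}\la K^{-1-4\de}$.
\end{lemma}

\begin{proof}
Only the $\cS_M$ norms of the family will be used. We have
\[
V^K=\big(\cG(\theta_{\le K})-\cG(\theta_{\le K/2})\big)v_{\le K}+\big(\cG(\theta_{\le K/2})-H\big)v_K .
\]
By telescoping and Lemma \ref{l:DN}(a), up to a negligible error this is the sum of the terms
\[
\int_0^1D\cG(\hat\theta)[\theta_M]\hat v\,d\varsigma,\qquad\hat\theta=\theta_{\le M/2}+\varsigma\theta_M,\qquad K^{1-\e}\le M\le K .
\]
Here $\hat v=v_{\le K}$ if $M=K$, and $\hat v=v_K$ otherwise. By Lemma \ref{l:DN}(b) and \eqref{Sizes}, each term is $\la K^{-\f58+\f38-4\de}$ in $L^\infty L^2$ and $\la K^{-\f54+\f14-4\de}$ in $L^2L^q$. This proves \eqref{V1}, and also $\|V^{\le K}\|_{L^\infty}\la K^{1/4}$.

For $K\le N/C_0$, Lemma \ref{l:DN}(c) and \eqref{Bil} give, with all functions truncated at $K$,
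\[
\|V\|_{\cZ_N}\la\|\theta\|_{L^\infty}\|(v,Hv)\|_{\cZ_N}+\|\theta\|_{\cZ_N}\|V\|_{L^\infty}+N^{-99}\la N^{-\f34}K^{\f38}.
\]
The same pointwise bound and \eqref{Holder} then give $\|V^{\le K}\|_{\cY_N}\la N^{-3/2}K^{3/8}$. For the second half of \eqref{V2}, use the displayed bound up to frequency $N^{6/11}$ and \eqref{V1} above it.

Next put $Y=\p_x^{-1}\theta_M$ and $\hat U=\cG(\hat\theta)\hat v=H\hat v+\hat V$. Formula \eqref{Shape} with $X=0$ yields
\[
D\cG(\hat\theta)[\theta_M]\hat v=B(\theta_M,\hat v)-|D|(Y\hat V)-(\cG(\hat\theta)-H)\p_x(Y\hat U)-D^\perp\cG(\hat\theta)[Y\hat\theta_x]\hat v .
\]
The products of $Y$ with $\hat v$, $H\hat v$, $\hat U$ or $V^{\le K_*}$ are $\la K^{-\f{15}8-4\de}$ in $L^4L^2$. We treat the four terms in turn.
\begin{itemize}
\item The first terms add up to $B^K$, by \eqref{Bsym}.
\item Apply \eqref{V1} to the family $(\hat\theta,\hat v)$. Up to an error $\la K^{-1-4\de}$ in $L^2L^\infty$, the function $\hat V$ equals $V^{\le K_*}$ if $M=K$, and zero otherwise. The error contributes $\la NK^{-\f{25}8-6\de}$ in $L^2$.
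\item By Lemma \ref{l:DN}(a),(b), the increment of $\cG\p_x$ at frequency $M'$ has operator norm $\la M'\|\theta_{M'}\|_{L^\infty_x}+M'^{-90}$, and its output is negligible above $M'^{1+\e}$. So the operator norm of $P_N(\cG-H)\p_x$ is $\la N^{-1/4}$ in $L^4_t$. The third term is thus $\la N^{-\f14}K^{-\f{15}8-4\de}$ in $L^2$.
\item By \eqref{Sizes}, $\|Y\hat\theta_x\|_{L^2}\la K^{-\f{19}8-4\de}$ and $\|Y\hat\theta_x\|_{L^4L^2}\la K^{-\f{17}8-2\de}$. Also $\|\hat v\|_{L^4L^q}\la K^{\f14-2\de}$. By Lemma \ref{l:DN}(b), the last term is $\la K^{-\f{17}8-6\de}$ in $L^1L^2$ and $\la K^{-\f{15}8-4\de}$ in $L^2$.
\end{itemize}
These bounds prove \eqref{V3} and \eqref{V4}.
\end{proof}

\subsection{The tangential velocity}
Write $T=T_{hl}+T_{hh}+T_V$, with $T_V=\p_x^{-1}(\theta_xV)$. Here $T_{hl}$ collects the terms $\p_x^{-1}(\p_x\theta_K\,Hv_{K'})$ in which $K$ and $K'$ differ by a factor of at least $8$, and $T_{hh}$ collects the others. Let
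\[
\|e\|_E=\|e\|_{L^\infty_x}+\sup_{N>1}N^{\f12}\|P_Ne\|_{L^2_x}.
\]
We have
\begin{equation}\label{E1}
\|\p_x^{-1}g\|_E\lesssim\|g\|_{L^1_x},\qquad\|\p_x^{-1}(gh)\|_E\lesssim\|g\|_{H^{1/8}}\|h\|_{H^{-1/8}}.
\end{equation}
The second bound follows from the paraproduct decomposition and the fact that indicators of half-lines multiply $H^{1/8}$. Bernstein's inequality gives $\|P_N(eg_M)\|_{L^2_x}\lesssim\min(M/N,N/M)^{1/2}\|e\|_E\|g_M\|_{L^2_x}$, and hence
\begin{equation}\label{E2}
\|P_N\cD(e,u_M)\|_{L^2_x}\lesssim N^{1-\sigma_0}M^{\sigma_0}\|e\|_E\|u_M\|_{L^2_x}.
\end{equation}

\begin{lemma}\label{l:T}
For an admissible family and $L^{1-\e}\le K\le L$, we have $T^K=\p_t\ell^K+T_2^K+e^K$, where
\[
\|\ell^K\|_{L^\infty E}\la L^{-\f94-4\de},\qquad\|\p_t\ell^K\|_{L^2E}\la L^{\f14-4\de},\qquad\|e^K\|_{L^2E}\la L^{-1-3\de}.
\]
The function $T_2^K$ is a sum over $K'\le K$ of forms of size $K^{1/2}K'$ in $(u_K,u_{K'})$. The function $\ell^K_x$ is a combination of $O(1)$ products $\theta'_K\theta'_{K'}$ of regularizations, with $K'\sim K$.
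\end{lemma}

\begin{proof}
We put $T_{hl}^K$ into $T_2^K$. The function $\p_xT_{hh}^K$ is a combination, over $K/4\le K'\le K$, of
\[
\p_x\theta_KHv_{K'}+\p_x\theta_{K'}Hv_K=\p_x(\theta_KHv_{K'}+\theta_{K'}Hv_K)-(\theta_K|D|v_{K'}+\theta_{K'}|D|v_K).
\]
The first bracket goes into $T_2^K$. The first component of $\cP u'$ is $\theta'_t-|D|v'$. So the second bracket equals $\p_t(\theta_K'\theta_{K'}')$ up to an error whose $L^2L^1$ norm is
\[
\la L^{-2\sigma_0}\big(\Lambda_L+L^{\f52}\Lambda_L^{-1}\big)\lesssim L^{-1-3\de}.
\]
This defines $\ell^K$, and its bounds follow from \eqref{E1}.

We put $T_V^K=\p_x^{-1}(\p_x\theta_KV^{\le K/2}+\p_x\theta_{\le K}V^K)$ into $e^K$. The pieces $V^{K'}$ with $K'>K_*$ are handled by \eqref{E1} and their $L^2H^{-1/8}$ bound. The product $\p_x\theta_KV^{\le K_*}$ has frequency $\sim K$, up to a negligible error. By \eqref{V2} it contributes $\la K^{-\f12-\f18-\f6{11}}$.
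\end{proof}

Let $C_1=64C_0$. For $N\ge N_0(\cA)$ we define the transport coefficient
\[
b_N=v_1-P_{\le\mu_N}T^{\le N/C_1}=v_1-P_{\le\mu_N}T^\flat,\qquad T^\flat=(T_{hh}+T_V)^{\le N/C_1}.
\]
For $N<N_0$ we set $b_N=0$. By \eqref{Holder}, \eqref{Bil}, \eqref{V1} and \eqref{V2},
\begin{equation}\label{Tflat}
\|T^\flat_x\|_{L^\infty L^1}\lesssim N^{\f14-4\de},\qquad\|T^\flat_x\|_{\cY_{N'}}\la N^{-\f54-4\de}\quad(N/8\le N'\le8N).
\end{equation}
So if $u$ is real and $(u_M)_{M\le N}$ is admissible, then $b_N$ is good with constant $C\cA$. For $b^\sharp$ one takes the real part of the regularization of $v_1$ in $\cX_{1,N}$.

Since $P_{\le\mu_N}T_{hl}=0$, only terms with $K'\sim K$ contribute to $P_{\le\mu_N}T_2^K$, and these are $\la K^{-1-4\de}$ in $L^2L^\infty$. Lemma \ref{l:T} with $L=K$, together with \eqref{Bil}, therefore gives for admissible $(u_M)_{M\le K}$
\begin{equation}\label{TB}
\|P_{\le\mu_N}T^K\|_{\cB_N}\lesssim K^{-1-2\de}\qquad(K\le N/C_1).
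\end{equation}

\subsection{Bounds for the source terms}
A solution of \eqref{Eq} satisfies
\[
(\cP+A[b_N])u_N=\cR_N(u):=P_N\cN(u)+A[b_N]P_Nu .
\]

\begin{proposition}\label{p:Non}
For an admissible family and $N\le L^{1+\e}$, we have $\|\cR_N^L\|_{\cF_{N,L}}\la N^{-\sigma_0}L^{-\de}$.
\end{proposition}

\begin{proof}
We must show that each term $f$ of $\cR_N^L$ satisfies, for all test functions $w$,
\begin{equation}\label{Goal}
|\langle f,w\rangle|\la N^{-\f18-2\de}L^{-1-\de},\qquad\|f\|_{L^2}\la N^{-\f18-2\de}L^{\f14-2\de}.
\end{equation}
When $N\sim L$, \eqref{Holder} shows that a form of size $c$ in $(g,u_L)$ satisfies \eqref{Goal} provided
\begin{equation}\label{Low}
c\big(\|g\|_{\cY_N}+\|g\|_{\cY_L}\big)\la L^{-\de},\qquad c\|g\|_{L^2L^\infty}\la L^{\f54-2\de}.
\end{equation}
This holds with $c=1$ when $g$ is the derivative of $v_1$, $Hv_1$ or $P_{\le\mu_N}T^\flat$. So commutators with these three functions are harmless. The increment of $A[b_N]P_Nu$ is $A[b_N]P_Nu_L$, and it will be cancelled in Steps 2 and 4.

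\smallskip
\emph{Step 1: cubic forms.} We claim that \eqref{Goal} holds for every form with inputs at frequencies $K_1\ge K_2\ge K_3$, where $K_1\sim L$, whose size is
\begin{equation}\label{Cub}
N^{-\f12}K_1^{\f32}K_2^{\f12}K_3 .
\end{equation}
The size times the norms of the inputs is $\lesssim\Xi:=N^{-\f12}L^{\f38}K_2^{-\f58}K_3^{-\f18}(LK_2K_3)^{-2\de}$. The form vanishes unless $\max(N,K_2)\sim L$. Pair the first input with the third, and the second with $w$. By \eqref{BilLoss},
\[
|\langle f,w\rangle|\la\Xi\,L^{-\f32}\min(N,K_2)^{\f58}K_3^{\f58}.
\]
This is $\lesssim N^{\f18}L^{-\f54-4\de}$ if $K_2\sim L$, and $\lesssim L^{-\f98-6\de}$ if $N\sim L$. The $L^4L^\infty$ norms give $\|f\|_{L^2}\la\Xi(K_2K_3)^{-1/8}\lesssim N^{-1/8}$. This proves the claim, which covers the term $\p_x(\theta_x^3)$.

\smallskip
\emph{Step 2: quadratic terms.} These are $\p_xB$ and $\f12\p_x((Hv)^2-v^2)$. Let $m$ be the smallest of the two input frequencies and $N$; the other two are $\sim L$. The symbol of $(Hv)^2-v^2$ vanishes when the input frequencies have opposite signs. By this and \eqref{Bsym}, the size is $Lm^{3/2}$ if $m$ belongs to an input, and $N^2L^{1/2}$ if $m=N$. The size times the norms of the inputs is, respectively,
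\[
\Xi_1=L^{1-\sigma_0}m^{\f38-2\de},\qquad\Xi_2=N^2L^{-\f74-4\de}.
\]
For normalized factors, the product of the two high ones is $\la L^{-1/8}$ in $L^2$, and a high-low product is $\la L^{-3/4}m^{5/8}$. This gives the $L^2$ bound in \eqref{Goal}. It also gives the other bound when $N=1$.

Let $m\ge2$. Split according to the components $\pm$ and the signs of the three frequencies. By strict superadditivity of $\omega$ on $(0,\infty)$, the resonance function $\Omega=\pm\omega(\xi_1)\pm\omega(\xi_2)\pm\omega(\xi_1+\xi_2)$ satisfies $|\Omega|\gtrsim L^{3/2}m$. Its reciprocal is smooth at scale $m$ in the low frequency and at scale $L$ in one high frequency. So division by $\Omega$ reduces the size by the factor $L^{3/2}m$.

Replace the inputs by their regularizations and integrate by parts in time. Put $\beta=m/L$ in the first case and $\beta=1$ in the second. For a form of size $1$ with normalized factors, we obtain the bound
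\[
\f{m^{\f12}+\Lambda_LL^{-\f34}m^{\f58}+\beta\Lambda_LL^{-\f18}}{L^{3/2}m}+\Lambda_L^{-1}\Big(L^{-\f34}m^{\f58}+\f mLL^{-\f18}\Big).
\]
The numerator comes from the boundary terms, from $\cP$ falling on a high factor, and from $\cP$ falling on the low factor. The last part is the cost of regularizing. In the first case we get
\[
|\langle f,w\rangle|\la\Xi_1\big(L^{-1-\de}m^{-\f38}+L^{-2+\de}m^{\f58}\big)\lesssim L^{-\sigma_0-\de}.
\]
In the second case we get $\Xi_2L^{-\f38+\de}N^{-1}=NL^{-\f{17}8-3\de}$. Both imply \eqref{Goal}.

If an input has frequency $m=1$, it is $v_1$ by \eqref{Bsym}. Up to harmless commutators, the contribution to the equation for $u^\pm$ is
\[
-P_N(v_1\p_xu_L^\pm)-P_N(Hv_1\,|D|u_L^\mp).
\]
The first term cancels $A[v_1]P_Nu_L$, up to a commutator. For the second we repeat the integration by parts, with $\Omega$ the sum of $\omega$ at the two high frequencies. Since $\|\p_tHv_1'\|_{L^2}\lesssim\Lambda_L/L$, the same bound results.

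\smallskip
\emph{Step 3: the other terms containing $V$.} In the first equation use \eqref{V3}. The term $P_N\p_xG^L$ is $\la N^{\f34}L^{-\f{15}8-4\de}$ in $L^1L^2$ and $\la N^2L^{-\f{15}8-4\de}$ in $L^2$, which suffices. In the second equation, $P_N\p_x$ has size $N^{-1/2}$ in our normalization, and it acts on
\[
Hv_LV^{\le L/2}+Hv_{\le L}V^L+\tfrac12V^L(V^{\le L}+V^{\le L/2}).
\]
The terms $Hv_LV^{\le L_*}$ and $\p_x|D|(V^{\le L_*}\p_x^{-1}\theta_L)$ are negligible unless $N\sim L$. In that case they satisfy \eqref{Low} with $c=L$, by \eqref{V1} and \eqref{V2}.

For $Hv_MV^K$ with $K>L_*$, only frequencies $\lesssim M'=\max(M,N)$ of $V^K$ contribute. Pair $Hv_M$ with $w$ and use \eqref{V4}. This gives
\[
|\langle f,w\rangle|\la N^{-\f12}\cdot M'L^{-\f{15}8-4\de}\cdot M'^{-\f38}N^{\f58}\la N^{\f18}L^{-\f54-4\de},
\]
while $\|f\|_{L^2}\la N^{-1/2}L^{-5/8}$ by \eqref{V1}. Finally, the product law $H^{-1/8}\cdot H^{1/4}\subset H^{-3/8}$ shows that the terms quadratic in $V$ contribute $\la N^{-\f18}L^{-1-4\de}$ in $L^2$.

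\smallskip
\emph{Step 4: tangential terms.} These are $P_N\cD(T^K,u_M)$ with $\max(K,M)=L$. Suppose first that $N/8\le L\le8N$, and sum the terms with $K\le N/C_1$. The part coming from $T_{hl}$ has size \eqref{Cub}. The part coming from $P_{\le\mu_N}T^\flat$ cancels the rest of $A[b_N]P_Nu_L$, up to commutators. The part coming from $P_{>\mu_N}T^\flat$ satisfies \eqref{Low} with $c=L$, because \eqref{Tflat} gives
\[
\|P_{>\mu_N}T^\flat\|_{\cY_{N'}}\la\mu_N^{-1}N^{-\f54-4\de}=N^{-1-3\de},\qquad\|T^\flat\|_{L^\infty}\lesssim N^{\f14-4\de}.
\]
For other $N$, the terms with $K<L^{1-\e}$ are negligible. So we may assume $K\ge L^{1-\e}$ and apply Lemma \ref{l:T}.

The contribution of $e^K$ is handled by \eqref{E2}. That of $T_2^K$ consists of cubic forms of size $K^{1/2}K'(M+N^{-1/2}M^{3/2})$ with $K'\le K$. This is bounded by \eqref{Cub} for each of the three positions of $M$ relative to $K$ and $K'$.

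For $\ell=\ell^K$, the $L^2$ bound in \eqref{Goal} follows from \eqref{E2}. In the pairing, replacing $u_M$ by its regularization $u'$ costs $N^{1-\sigma_0}L^{\f14-4\de}\Lambda_L^{-1}=N^{1-\sigma_0}L^{-1-3\de}$. Now use the identity
\[
\cD(\ell_t,u')=\cP\cD(\ell,u')-\cD(\ell,\cP u')+\big([\p_x|D|,\ell]v',\ -\p_x[\p_x^3,\ell]\theta'_x\big).
\]
In the first term we move $\cP$ onto $w$; for $N=1$ its adjoint differs from $-\cP$ by a bounded operator. By \eqref{E2}, the first two terms and the boundary terms contribute $\la N^{1-\sigma_0}L^{-\f94-4\de}\Lambda_L$, which suffices. The commutators are forms of size $N^{-1/2}L^2M$ in $(\ell_x,u')$, so Step 1 applies to them.
\end{proof}

We say that $u$ is \emph{controlled} if it is real, $\|u\|_{\cX^{\sigma_0}}\le\cA$, and $\theta_{\le K}(t)\in\f12\cO$ for all $K\ge K_0$.

\begin{corollary}\label{c:Non}
There are numbers $c_{N,L}\lesssim_jL^{-\de/2}\min(1,(L/N)^j)$, for every $j$, which tend to zero with $\tau$ for fixed $N$ and $L$, and have the following property. If $u,\tilde u$ are controlled and $d=\|u-\tilde u\|_{\cX^-}$, then
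\begin{align}
\|\cR_N^L(u)\|_{\cF_{N,L}}&\le c_{N,L}N^{-\sigma_0},\label{N1}\\
\|\cR_N^L(u)\|_{\cF_{N,L}}&\le c_{N,L}N^{-\sigma_0}L^{\sigma_0}\|u_L\|_{\cX_{L,L}}\qquad(L>K_0),\label{N2}\\
\|\cR_N^L(u)-\cR_N^L(\tilde u)\|_{\cF_{N,L}}&\le c_{N,L}N^{-\sigma_0}Ld,\qquad\|b_N(u)-b_N(\tilde u)\|_{\cB_N}\lesssim d.\label{N3}
\end{align}
\end{corollary}

\begin{proof}
By \eqref{Crude}, $\|\cR_N^L\|_{L^2}\lesssim_j\tau^{1/2}L^C(L/N)^j$. Combine this with Proposition \ref{p:Non}, taking a geometric mean with a small weight on the crude bound when $L<N\le L^{1+\e}$. We obtain \eqref{N1} for all families that are admissible with constant $2\cA$.

The expression $\cR_N^L$ is holomorphic in the family, and for $L>K_0$ it vanishes when $u_L=0$. The Schwarz lemma applied to $u_L\mapsto\zeta u_L$ gives \eqref{N2}. The family $u+\zeta(\tilde u-u)$ is admissible with constant $2\cA$ when $\zeta$ is within $c/(Ld)$ of $[0,1]$. Cauchy's inequality then gives the first half of \eqref{N3}. The same argument applied to \eqref{TB} gives the second half, since $\sum_KK^{-2\de}<\infty$.
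\end{proof}

\section{Low regularity well-posedness of the hydroelastic waves}\label{s:LWP}

In this section we prove Theorem \ref{t:Main}, first for \eqref{Arc} and then for \eqref{Hol}.

\subsection{Uniform bounds}
Let $\mathcal U$ be a small $H^\sigma$ ball about $u^0$, and let $\cA=C_*(1+\|u^0\|_{H^\sigma})$ with $C_*$ large. For $u_0\in\mathcal U$ and large $\bar N$, consider
\[
\cP u=P_{\le\bar N}^2\cN(u),\qquad u(0)=P_{\le\bar N}u_0 .
\]
As long as $\theta\in\cO$, this is an ordinary differential equation for $L^2$ functions with spectrum in $|\xi|\le2\bar N$. With the truncated operator $A[b_N]$, the piece $u_N$ has source $P_{\le\bar N}^2\cR_N$ plus a form of size $1$ in $(\p_xb_N,u_N)$. The latter has $\cF_{N,N}$ norm $O(N^{-1/2}\|u_N\|_{\cS_N})$, and is absorbed when $N_0$ is large.

If $u$ is controlled on $[0,\tau]$, then \eqref{Lin} and \eqref{N1} give
\[
\|u\|_{\cX^{\sigma_0}}\le C\|u_0\|_{H^\sigma}+o(1)\qquad(\tau\to0),
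\]
uniformly in $\bar N$ and $u_0$, with $C$ independent of $\cA$. They also give $\|u_N(t)-u_N(0)\|_{L^2_x}=o(1)$ for each $N$. Since $\sigma_0>1$, it follows that $\theta_{\le K}(t)\in\f14\cO$ for small $\tau$.

These improved bounds propagate. Indeed, the norms do not increase when the interval shrinks. For a Galerkin solution they increase by at most a fixed factor when the interval is slightly extended: continue $u'$ by the flow of $\cP$ for finitely many $L$, and take $u'=u$ for large $L$. Hence the Galerkin solutions exist and are controlled on a common interval $[0,\tau]$.

For any $\sigma'\ge\sigma_0$, \eqref{Lin} and \eqref{N2} give, for all $L\ge N$,
\begin{equation}\label{High}
N^{\sigma'}\|u_N\|_{\cX_{N,L}}\le CN^{\sigma'}\|P_Nu_0\|_{L^2_x}+C_{\sigma'}N^{-\de/2}\big(1+\|u\|_{\cX^{\sigma'}}\big).
\end{equation}
We absorb the last term for large $N$, and use the $\cX^{\sigma_0}$ bound for the remaining $N$. Thus $\|u\|_{\cX^{\sigma'}}\lesssim_{\sigma'}1+\|u_0\|_{H^{\sigma'}}$ on the same interval.

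\subsection{Differences and rough solutions}
For controlled $u$, the series $\sum_LP_N\cN^L(u)$ converges in distributions by \eqref{N1}. It defines $P_N\cN(u)$, and so gives \eqref{Eq} a meaning.

Let $u,\tilde u$ be controlled solutions with data in $\mathcal U$, and let $d=\|u-\tilde u\|_{\cX^-}$. To compare $u_N$ with $\tilde u_N$, first change the coefficient $b_N$, and then the datum and source. The last factor in \eqref{Stab} is $O(N^{-\sigma_0-\de/2})$. So Proposition \ref{p:Lin} and \eqref{N3} give
\begin{equation}\label{Diff}
\f{N^{\sigma_0}}{L'}\|u_N-\tilde u_N\|_{\cX_{N,L'}}\le CN^{\sigma_0-1}\|(u_N-\tilde u_N)(0)\|_{L^2_x}+\Big(C\sum_Lc_{N,L}+C_\cA1_{N\ge N_0}N^{-\f\de4}\Big)d .
\end{equation}
The constant $C_\cA$ does not depend on $N_0$. Choose $N_0$ large and then $\tau$ small, so that the bracket is at most $\f12$. Then $d\lesssim\|(u-\tilde u)(0)\|_{H^{\sigma_0-1}}$. Square summing \eqref{Diff} with $L'=N$ gives \eqref{Lip} with $s'=-\f{11}8+2\de$.

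For two Galerkin solutions with parameters $\bar N\le\bar N'$, \eqref{Diff} holds for $N\le\bar N/16$. For larger $N$ its left side is $O(\cA/\bar N)$. So the Galerkin solutions converge in $\cX^-$. The limit is controlled, solves \eqref{Eq} by \eqref{N1} and \eqref{N3}, and inherits the bounds \eqref{High}. In particular it is smooth if $u_0$ is.

With $\sigma'=\sigma$, \eqref{High} gives
\[
\|P_{>N}u\|_{L^\infty H^\sigma}\lesssim\|P_{>N/4}u_0\|_{H^\sigma}+N^{-\de/2}.
\]
Together with \eqref{Lip}, this shows that $u\in C([0,\tau];H^\sigma)$ and that $u$ depends continuously on $u_0$.

Finally, every embedded solution in $C_tH^\sigma\cap\cX^{\sigma_0}$ is controlled on short intervals, for suitable $\cA$ and $\theta^0$. So \eqref{Diff} gives uniqueness in this class, which contains the smooth solutions. This proves Theorem \ref{t:Main} for \eqref{Arc}.

\subsection{Return to holomorphic coordinates}

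\begin{lemma}\label{l:Coord}
Let $x=0$ correspond to $\alpha=0$. For $s>-\f38$, the map $(\bw,R)\mapsto(\theta,v)$ is a homeomorphism between the two sets of embedded pairs in $\cH^s$.
\end{lemma}

\begin{proof}
If $(\bw,R)$ is embedded, then $Z$ is univalent by the argument principle. So $\log Z_\alpha=\rho+i\theta$ is holomorphic and lies in $H^\sigma$, and $x=\int_0^\alpha e^\rho$. Composition with this diffeomorphism or its inverse is bounded on $H^\sigma$ and $H^s$. It depends strongly continuously on $\rho$, by density of $C_c^\infty$. This gives continuity in one direction.

Conversely, let $(\theta,v)$ be embedded. In the notation of Appendix \ref{s:DN}, define
\begin{equation}\label{Rho}
\rho=(I+\cK_2^t)^{-1}(H-\cK_1^t)\theta\in L^2(\R).
\end{equation}
Since $\p_x\cC^t=-\cC\p_x$, comparison with \eqref{Ueq} gives $\rho_x=\cG(\theta)\theta_x$, first for smooth $\theta$ and then by continuity. By Lemma \ref{l:DN}(a),(b), the increment of $\cG$ at frequency $K$ has norm $O(K^{|r|+\f12-\sigma+\e'})$ on $H^r$, for every $\e'>0$. Hence $\rho\in H^\sigma$ and $U\in H^s$ depend continuously on $(\theta,v)$.

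The relation $\rho_x=\cG\theta_x$ shows that $\rho+i\theta$ is the trace of a holomorphic function in the fluid, of growth $O(|z|^{1/2})$. By the Phragm\'en--Lindel\"of principle, this function tends to zero at infinity. Then $k=\int e^{-\rho-i\theta}dz$ is asymptotic to $z$, and on the surface $k_x=e^{-\rho}>0$. So $k$ maps the fluid conformally onto the lower half-plane. Its inverse is $Z$, and $\bw=e^{\rho+i\theta}-1$ and $R=e^{-i\theta}(v-iU)$ at the point $\alpha=k(x)$.
\end{proof}

Smooth solutions of \eqref{Hol} and \eqref{Arc} describe the same flows, with $z(t,x)=Z(t,k(t,x))$. The holomorphic function $-Z_t/Z_\alpha$ has the same imaginary part as $F$, and so differs from $F$ by a real function of time. The first equation in \eqref{Hol} thus fixes the origin of $\alpha$, through
\[
k_t=Te^{-\rho}+(\Re F)\circ k .
\]
By Lemma \ref{l:Coord}, it remains to show that this origin extends continuously to rough data. We integrate the equation over $[0,t]$ against $\varphi\in C_c^\infty(\R)$ with $\int\varphi=1$. The term $(\Re F)\circ k\in H^s$ depends continuously on $(\theta,v)$. So does each term of
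\[
\sum_K\int_0^t\!\!\int T^Kg\,dx\,dt',\qquad g=e^{-\rho}\varphi,
\]
and we show that this series converges uniformly.

The $\cX_{M,L}$ norm with $\Lambda_L^{-2}\sim h$ gives $\|\theta_M(\cdot+h)-\theta_M\|_{L^2}\lesssim M^{-\sigma_0}\min(1,M^{5/4}h^{1/2})$, where the shift is in time. So $\theta$ has modulus of continuity $h^{1/5}$ in $L^2H^{5/8}$. By \eqref{Rho} and \eqref{Kb}, $\theta\mapsto\rho$ is Lipschitz on $\cO$ from $H^{5/8}$ to $L^2_x$. Thus $g$ has modulus $h^{1/5}$ in $L^2L^1$.

Apply Lemma \ref{l:T} with $L=K$. The terms $T_2^K$ and $e^K$ are $O(K^{-1/2})$ in $L^2L^\infty$. For $\p_t\ell^K$, mollify $g$ in time at scale $h=K^{-5/2}$ and integrate by parts. The result is
\[
O\big(K^{\f14}h^{\f15}+K^{-\f94}h^{-\f45}\big)=O(K^{-\f14}).
\]
The series therefore converges uniformly, and Theorem \ref{t:Main} is proved. \qed

\section{Failure of the Lipschitz bound below $-3/8$}\label{s:Sharp}

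We prove Theorem \ref{t:Sharp} by phase decoherence, a mechanism familiar from \cite{CCT}. We may assume $s>-1$. Suppose that $r,\tau,C$ exist, and let $\Phi_t$ be the flow.

\emph{Approximate solutions are accurate.} Let $u^a$ be a smooth curve in the ball of radius $r/2$, with residual $e=\cP u^a-\cN(u^a)$. By Theorem \ref{t:Main}, $u^a(t+h)-\Phi_h(u^a(t))=he(t)+O(h^2)$ in every Sobolev norm, uniformly in $t$. Telescope over a fine partition and use \eqref{Lip}. This gives
\begin{equation}\label{Fan}
\|u^a(t)-\Phi_t(u^a(0))\|_{\cH^{s'}}\le C\int_0^t\|e\|_{\cH^{s'}}\,dt',\qquad t\le\tau .
\end{equation}

\emph{Wave packets.} Fix $t_0>0$, a Schwartz function $g_0$, and a small $\e>0$. Let $a\to0$ and $\eta=a^{1+\e}$. For $0\le t\le t_0a^{-2}$ put
\[
\phi=x-t,\qquad g=\big(g_0e^{-i\gamma|g_0|^2a^2t}\big)\big(\eta(x-\tfrac52t)\big),\qquad\gamma=-\f{23+42\nu}{112}\neq0 .
\]
We define a real approximate solution by
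\[
u^+=age^{i\phi}+a^2\sum_{n=\pm2}g_ne^{in\phi}+a^3\sum_{n=-1,\pm3}g_ne^{in\phi},
\]
where the $g_n$ are monomials in $g$ and $\bar g$. The envelopes are cut off to $|\xi|\le\f1{10}$, at a cost $O(a^\infty)$. We say that a function has \emph{order} $c$ if all its Sobolev norms are $O(c\eta^{-1/2})$.

Split the kernel in \eqref{Ker} at $|x-y|=a^{-C}$. This shows that $\cG(\zeta\theta)$ is holomorphic and bounded on $L^2_x$ for $|\zeta|\le c/(a|\log a|)$. By Cauchy's inequality, and interpolation with Lemma \ref{l:DN}(a), the terms of degree at least four in $U$ have order $a^{4-\e}$. The terms of $\theta_xU$ of order $a^3$ are odd harmonics. The higher ones have $L^1_x$ norm $O(a^{3-2\e})$. So $T$ equals its quadratic part up to $O(a^{3-2\e})$, uniformly with all derivatives.

The remaining multipliers are smooth near the frequencies at which they act; see Appendix \ref{s:Res}. The one exception is \eqref{Bsym} near $\xi=0$, where it is $O(|\xi|)$. Freezing the envelopes in the nonlinear terms and correctors therefore causes errors of order $a^2\eta$. The dispersion of the leading envelope has order $a\eta^2$. Both are $o(a^3)$.

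On $e^{in\phi}$, the operator $\p_t+i\omega(D)$ acts as $i(|n|^{5/2}-n)$, which is nonzero for $n\ne0,1$. We choose the $g_n$ to cancel these harmonics. By Appendix \ref{s:Res}, the only term left up to order $a^3$ is $-i\gamma a^3|g|^2ge^{i\phi}$, and our choice of $g$ cancels it. Thus the residual has order $o(a^3)$. Moreover, on $|\xi|\le\f14$ its $v$ component is the derivative of a function of order $a^{4-2\e}$. Indeed, the terms of order $a^2$ in that equation are second harmonics, and those of order $a^3$ are odd harmonics.

\emph{Scaling.} Replace $(\theta,v)$ by $(\theta,\lambda^{3/2}v)(\lambda^{5/2}t,\lambda x)$ with $\lambda=a^{-\f45-\e}$. The time interval now has length $t_0a^{5\e/2}\to0$. The $\cH^s$ norm is $O(\lambda^{s+1}a\eta^{-1/2})$. It tends to zero for small $\e$, because $s+1<\f58$. So \eqref{Fan} applies.

In the original variables, the $\cH^{s'}$ norm is equivalent to $\lambda^{s'+1}$ times an $L^2_x$ norm, with weight $(\lambda^{-1}+|\xi|)^{s'+3/2}$ on $\theta$ and $(\lambda^{-1}+|\xi|)^{s'}$ on $v$. Since $s'\ge-\f32$, the low frequencies of the $v$ residual contribute at most the order $\lambda^{1/2}a^{4-2\e}=o(a^3)$. Hence the right side of \eqref{Fan} is $o(\lambda^{s'+1}a\eta^{-1/2})$.

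Apply this to two profiles $g_0$ and $\tilde g_0$, use \eqref{Lip}, divide by $\lambda^{s'+1}a\eta^{-1/2}$, and let $a\to0$. We obtain
\[
\big\|g_0e^{-i\gamma t_0|g_0|^2}-\tilde g_0e^{-i\gamma t_0|\tilde g_0|^2}\big\|_{L^2_x}\le C'\|g_0-\tilde g_0\|_{L^2_x},
\]
with $C'$ independent of $t_0$ and the profiles. Taking $\tilde g_0=(1+\beta)g_0$ and $\beta\to0$ gives $\|(1-2i\gamma t_0|g_0|^2)g_0\|_{L^2_x}\le C'\|g_0\|_{L^2_x}$. This is false for $g_0\neq0$ and large $t_0$. \qed

\appendix

\section{Estimates for the Dirichlet--Neumann operator}\label{s:DN}

All norms in this appendix are in $x$. For $z_x=e^{i\theta}$, let
\[
\cC f(x)=\f1\pi\,\mathrm{p.v.}\!\int\f{z_x(x)f(y)}{z(x)-z(y)}\,dy=Hf+\cK(\theta)f .
\]
The kernel of $\cK(\theta)$ is
\begin{equation}\label{Ker}
\f1\pi\p_x\log m=\f{e^{i\theta(x)}/m-1}{\pi(x-y)},\qquad m(x,y)=\int_0^1e^{i\theta(x+\varsigma(y-x))}\,d\varsigma .
\end{equation}
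The function $f=v-iU$ is $z_x$ times the trace of a holomorphic function in the fluid, which means that $\cC f=if$. The real part of this identity is
\begin{equation}\label{Ueq}
U=Hv+\cK_1v+\cK_2U,\qquad\cK_1=\f{\cK(\theta_+)+\cK(-\theta_-)}2,\qquad\cK_2=\f{\cK(\theta_+)-\cK(-\theta_-)}{2i},
\end{equation}
with $\theta_\pm=\theta$. We use \eqref{Ueq} to define $U=\cG v$ for independent complex $\theta_\pm$. We write $D\cG[\vartheta]$ and $D^\perp\cG[\vartheta]$ for the derivatives at $\theta_\pm=\theta$ in the directions $(\vartheta,\vartheta)$ and $(i\vartheta,-i\vartheta)$.

\begin{lemma}\label{l:DN}
Let $\theta^0\in H^1$ be real and define an embedded curve, and let $2<q<\infty$. On some complex $H^1$ ball $\cO$ about $\theta^0$, the operators $(I\pm\cK_2)^{-1}$ and $\cG$ are holomorphic and uniformly bounded on $L^2$ and $L^q$. Let $\theta\in\cO$ and $\vartheta$ have spectrum in $|\xi|\lesssim K$.
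\begin{enumerate}
\item[(a)] $\|\p_x^j(\cG(\theta)-H)\p_x^{l}\|_{L^2\to L^2}\lesssim_{j,l}K^{j+l+1}$.
\item[(b)] If $p,p_2\in\{2,q\}$ and $\f1p=\f1{p_1}+\f1{p_2}$, then
\[
\|D\cG[\vartheta]v\|_{L^p}+\|D^\perp\cG[\vartheta]v\|_{L^p}\lesssim\log(2K)\big(\|\vartheta\|_{L^{p_1}}+K^{-100}\|\vartheta\|_{L^2}\big)\|v\|_{L^{p_2}}.
\]
\item[(c)] For $N\ge K$, $|U-Hv|\lesssim\log(2N)\Av(\theta,|v|+|U|)+N^{-100}\|v\|_{L^2}$, with a measure depending only on $K$ and $N$.
\item[(d)] For smooth $v$, and bounded $X,Y$ whose derivatives lie in every $H^j$,
\begin{equation}\label{Shape}
D\cG[Y_x+\theta_xX]v+D^\perp\cG[\theta_xY-X_x]v=-\cG\p_x(vX+UY)-\p_x(vY-UX).
\end{equation}
\end{enumerate}
\end{lemma}

Identity \eqref{Shape} is the arclength form of the classical shape derivative formula \cite{CS,La}.

\begin{proof}
\emph{Kernel bounds.} For $\theta^0$, the function $m$ does not vanish and tends to $1$ at infinity. So $|m|\gtrsim1$ for $\theta$ near $\theta^0$. With $h=y-x$, the kernel of $D\cK[\vartheta]$ is bounded by
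\[
\f C{|h|}\int_0^1|\vartheta(x+\varsigma h)-\vartheta(x)|\,d\varsigma,
\]
and that of $\cK$ by the same expression with $\theta$. By Minkowski's inequality these kernels lie in $L^p_xL^{p'}_y$ for $2\le p<\infty$. Hence $\cK$ is compact on $L^p$ and holomorphic in $\theta\in H^1$.

If $\vartheta$ has frequency $\lesssim K$, the integral is $O(\min(1,K|h|)\Av(\vartheta))$. Use this for $|h|\le K^C$, and H\"older's inequality in $h$ beyond. For every $\theta\in\cO$ this gives
\begin{equation}\label{Kb}
\|D\cK[\vartheta]f\|_{L^p}\lesssim\log(2K)\big(\|\vartheta\|_{L^{p_1}}+K^{-100}\|\vartheta\|_{L^2}\big)\|f\|_{L^{p_2}}.
\end{equation}
If $\theta$ has frequency $\lesssim K$, differentiate the first form of \eqref{Ker} for $|h|\le1$ and the second for $|h|\ge1$. This shows that $\p_x^j\cK\p_x^l$ has Hilbert--Schmidt norm $O(K^{j+l+1})$.

\emph{Invertibility.} Let $\theta$ be real and let $g\in L^p$ be H\"older continuous. We claim that $(\cC\pm i)g$ vanishes if its real part does. By Plemelj's formulas, $(\cC\pm i)g=\p_x\Psi(z(x))$, where $\Psi$ is a primitive of the Cauchy integral of $g$ on one side of the curve. Then $\Re\Psi$ is constant on the curve, and $\Psi$ has growth $O(|z|^{1-1/p})$. Near infinity, each side lies in a sector of opening arbitrarily close to $\pi$. By the Phragm\'en--Lindel\"of principle $\Psi$ is constant, which proves the claim.

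Suppose that $U=\pm\cK_2U$ with $U\in L^p$ real. The kernel is weakly singular, so $U$ is H\"older continuous. For $f=-iU$, the claim gives $\cC f=\pm if$. Then $(\cC\pm i)(if)=\mp2f$ is purely imaginary, so $U=0$. By the Fredholm alternative, $I\pm\cK_2$ is invertible at $\theta^0$, and hence on a small ball. The claim also shows that \eqref{Ueq} is equivalent to $\cC f=if$ for real data.

\emph{Conclusion.} Part (a) follows from $\cG-H=(I+\cK_2(I-\cK_2)^{-1})(\cK_1+\cK_2H)$. Part (b) follows from \eqref{Kb} and $D\cG v=(I-\cK_2)^{-1}(D\cK_1v+D\cK_2U)$. Part (c) follows from \eqref{Ueq} by splitting the kernel at $|h|=N^C$.

For (d) we may take real data, by holomorphy. Put $\zeta=X+iY$ and vary the curve by $\dot z=\zeta z_x$. Then $\dot\theta_+=-i\zeta_x+\theta_x\zeta$, and $\dot\theta_-$ is its conjugate. Differentiating $\log(z(x)-z(y))$ and integrating by parts gives
\[
\dot\cC f=\p_x(\zeta\cC f)-\cC\p_x(\zeta f)=(i-\cC)\p_x(\zeta f).
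\]
So $g=\dot f-\p_x(\zeta f)$ satisfies $\cC g=ig$, that is, $-\Im g=\cG\Re g$. With $\dot f=-i\dot U$, this is \eqref{Shape}.
\end{proof}

\section{The resonant cubic coefficient}\label{s:Res}

Write $\cG(\theta)=H+\cG_1+\cG_2+\cdots$ by homogeneity in $\theta$. Let $Y=\p_x^{-1}\theta$ and $X=\p_x^{-1}(\theta_xY)$. Apply \eqref{Shape} at $\zeta\theta$ with $(\zeta X,Y)$, and expand at $\zeta=0$. We find
\[
\cG_1v=B(\theta,v),\qquad2\cG_2v=\p_x[X,H]v-|D|(Y\cG_1v)-\cG_1\p_x(YHv).
\]
Frequencies of $X$ below those of $v$ do not contribute to the commutator.

By phase invariance it suffices to compute with $g=1$. Subscripts now denote powers of $a$. We have $\theta_1=\cos\phi$, $v_1=\sin\phi$, $U_1=-\cos\phi$ and $B(\theta_1,v_1)=0$.

The mean of $T$ must be computed before the envelope is frozen. Let $\theta=\Re w$ and $U=-\Re|D|^{3/2}w$. The $w\bar w$ part of $\p_x^{-1}(\theta_xU)$ has the smooth symbol
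\[
\f{\xi\xi'}{4(\sqrt\xi+\sqrt{\xi'})},
\]
which equals $\f18$ at $\xi=\xi'=1$. Thus $T=a^2(\f18-\f14\cos2\phi)$ to leading order.

At second order, $\p_t\theta_2=|D|v_2$ and $\p_tv_2=-\p_x^4\theta_2-\sin2\phi$. Hence
\[
\theta_2=-\tfrac1{14}\sin2\phi,\qquad v_2=\tfrac1{14}\cos2\phi .
\]
At third order, $B(\theta_1,v_2)=0$ and $B(\theta_2,v_1)=\f1{28}\cos\phi$. The oscillating part of $X$ is $\f14\sin2\phi$, and only the commutator contributes to $\cG_2v_1$. This gives $\cG_2v_1=-\f18\cos\phi$. The expression $Hv_1Hv_2-v_1v_2$ has no first harmonic. The first harmonic of the cubic source is therefore $(c_\theta\sin\phi,\,c_v\cos\phi)$, where
\[
c_\theta=\Big(\f18-\f1{28}\Big)-\f14=-\f9{56},\qquad c_v=\f14+\f{3\nu}4 .
\]
The two parts of $c_\theta$ come from $V_x$ and $T\theta_x$, and those of $c_v$ from $\p_x(Tv)$ and $-\nu\p_x(\theta_x^3)$. In the equation for $u^+$, the coefficient of $e^{i\phi}$ is $\f i2(c_v-c_\theta)=-i\gamma$, with
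\[
\gamma=-\f{23+42\nu}{112}.
\]
For the physical value $\nu=\f12$, this is $\gamma=-\f{11}{28}$.

\end{document}
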